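\documentclass[a4paper,leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thmIntr}{Theorem}
\renewcommand{\thethmIntr}{\Alph{thmIntr}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[lem]{Example}
\newtheorem{setup}[lem]{Set-up}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\fJ}{\mathfrak J}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}

\title[Intermediate Jacobians, Prym varieties and curves]{Intermediate Jacobians of Fano threefolds, Prym varieties and curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

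\begin{document}

\begin{abstract}
We prove that the intermediate Jacobians of a general quartic double solid and of a general Gushel--Mukai threefold are not limits of Prym varieties. In particular, a general Gushel--Mukai threefold is not birational to a conic bundle. We also prove that the minimal genus of a curve on the intermediate Jacobian of a very general cubic threefold is $9$.
\end{abstract}

\maketitle

\section{Introduction}

Since the work of Clemens and Griffiths \cite{CG}, intermediate Jacobians of Fano threefolds have been studied by comparing them with abelian varieties built from curves. The comparison works best for conic bundles, whose intermediate Jacobians are Prym varieties \cite{Be2}. Quartic double solids and Gushel--Mukai threefolds (prime Fano threefolds of genus $6$) become birational to conic bundles when they acquire a node, and Beauville used this to show that the general ones are irrational. His argument leaves open whether the intermediate Jacobians of the smooth threefolds are themselves Prym varieties. The dimension of the singular locus of the theta divisor does not exclude it: this is at least $4$ for a ten-dimensional Prym variety, and at least $5$ for a quartic double solid \cite{Vo}. Our main result is that these intermediate Jacobians are, in general, not even limits of Prym varieties.

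We work over $\mathbb C$, and ``general'' refers to a dense Zariski open set. We use two ways of comparing a principally polarized abelian variety $A$ with Jacobians. The first is the invariant
\[
g_{\min}(A)=\min\{\,g(C)\mid C \text{ is a smooth connected curve and } J(C)\text{ surjects onto }A\,\}.
\]
For the second, let $\cP_p\subset\cA_p$ be the closure of the locus of Prym varieties of connected \'etale double covers of smooth curves. It contains the Jacobians. We say that $A$ is \emph{of Prym type} if it is a polarized product of factors, each of which lies in some $\cP_p$.

The intermediate Jacobian of a cubic threefold $Y$ is of Prym type. The problem of computing $g_{\min}(J(Y))$ for very general $Y$ is posed in \cite[\S5]{JS}. It is known that $J(Y)$ is not isogenous to a Jacobian (see \cite{NP} and \cite[Theorem 1.2]{dGFS}), so the answer is at least $6$.

\begin{thmIntr}\label{cubic}
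Let $Y$ be a very general cubic threefold. Then $g_{\min}(J(Y))=9$.
\end{thmIntr}

Here is the main theorem.

\begin{thmIntr}\label{main}
Let $X$ be a general quartic double solid or a general Gushel--Mukai threefold. Then $J(X)$ is not of Prym type. In particular $J(X)\notin\cP_{10}$.
\end{thmIntr}

This conclusion passes to threefolds that degenerate to a quartic double solid (Proposition~\ref{special}). As a result we can treat all families of smooth Fano threefolds, and some singular ones.

\begin{thmIntr}\label{list}
Let $X$ be a general member of one of the $105$ families of smooth Fano threefolds. Then $J(X)$ is of Prym type if and only if $X$ is birational to a conic bundle. Both properties fail for exactly eight families:
\begin{itemize}
\item the prime Fano threefolds of genus $2$, $3$, $4$ and $6$;
\item the double Veronese cone, the quartic double solid, and their Fano blow-ups along an elliptic curve.
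\end{itemize}
Both also fail for desingularizations of a general one-nodal double Veronese cone and of a general quartic threefold containing a plane.
\end{thmIntr}

In genus $2,3,4$ and for the smooth double Veronese cone, the absence of conic bundle structures is known by the method of maximal singularities (see \cite{Gr} and \cite[\S14]{Pr1}). Prokhorov lists the cases of quartic double solids, threefolds of genus $6$ and singular double Veronese cones as open \cite{Pr1,Pr2}. The first of these was recently settled, for every smooth quartic double solid, by Cavenaghi, Katzarkov, Pomerleano and Zhang using quantum cohomology \cite[\S7]{CKPZ}. In that case only our statement about $J(X)$ is new. Theorem~\ref{list} answers the other two cases for the general member. We make no claim about special members.

Theorem~\ref{cubic} is proved by studying the multiplication of holomorphic forms on a family of curves with split Jacobian. This forces a curve of genus at most $8$ to be a double cover of a curve of genus $3$, and a specialization to the chordal cubic excludes such covers.

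For Theorem~\ref{main} we let the branch quartic become a double quadric. The intermediate Jacobian then tends to an extension of $J(C)$ by $\mathbb G_m$, where $C\subset\PP^1\times\PP^1$ has bidegree $(4,4)$. The abelian part is of Prym type, and the obstruction lies in the extension class. Extension classes were used by Collino \cite{Co1} and Bardelli \cite{Bar} to distinguish intermediate Jacobians from Jacobians. We prove the following criterion for Prym varieties, in which $W_2-W_2\subset J(C)$ is the set of classes $x+y-x'-y'$.

\begin{thmIntr}\label{rankone}
Let $C$ be a smooth curve of genus $g\ge6$ with $\End J(C)=\ZZ$. Suppose that a one-parameter family in $\cP_{g+1}$ degenerates to the extension of $J(C)$ by $\mathbb G_m$ with class $e\in J(C)$. Then $re\in W_2-W_2$ for some integer $r\neq0$.
\end{thmIntr}

\section{Genus of curves on the intermediate Jacobian of a very general cubic threefold}

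In this section $Y$ is a very general cubic threefold, so that $J(Y)$ is simple. We first construct a curve of genus at most $9$.

\begin{ex}\label{nine}
Projection from a line $\ell\subset Y$ gives a conic bundle whose discriminant is a plane quintic. The components of the singular conics form a nodal curve of arithmetic genus $11$, which maps finitely to the Fano surface of $Y$, and hence to $J(Y)$. This curve has a node for each plane that cuts out a cycle $\ell+2\ell'$ on $Y$.

By \cite{LNR}, the lines $\ell$ admitting such a plane form a curve with $1485$ nodes, whose normalization is the curve of the lines $\ell'$. For $\ell$ one of these nodes there are two such planes. Our curve of arithmetic genus $11$ then has two nodes. They do not disconnect it, because two nodes do not disconnect a plane quintic. Thus its components have geometric genus at most $9$, and $g_{\min}(J(Y))\le9$.
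\end{ex}

For the lower bound we use the codifferential of the Torelli map on a locus of split Jacobians, as in \cite{CGT,MP}.

\begin{setup}\label{cubicsetup}
Suppose that $h=g_{\min}(J(Y))\le 8$. Then $h\in\{6,7,8\}$ by \cite[Theorem 1.2]{dGFS}. Spreading out, we get a smooth ten-dimensional base $B$ dominating the moduli space of cubics, a family of curves $C_b$ of genus $h$, and a family of surjections $J(C_b)\to J(Y_b)$. Fix a very general $b$ and drop it from the notation. Then $J(C)$ is isogenous to $J(Y)\times P$, with $\dim P=w=h-5$, and accordingly
\[
H^0(\omega_C)=V\oplus W,\qquad \dim V=5,\quad \dim W=w.
\]
The tangent space $T=T_bB$ pairs with $H^0(\omega_C^2)$ through the Kodaira--Spencer map. It annihilates the span $V\cdot W$ of the mixed products, since the splitting persists over $B$.

The theta divisor of $J(Y)$ has a triple point with tangent cone $Y\subset\PP(V^*)$ \cite{Be3}. Let $\fJ\subset\Sym^2V$ be the span of the five partial derivatives of its equation. By the heat equation and the infinitesimal Torelli theorem for cubics, $\fJ$ is the annihilator of $T$ in $\Sym^2V$. In particular $T$ injects into $H^0(\omega_C^2)^*$, and
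\begin{equation}\label{inJ}
\text{every } q\in\Sym^2V \text{ whose image in } H^0(\omega_C^2) \text{ lies in } V\cdot W \text{ belongs to } \fJ .
\end{equation}
As $Y$ is smooth, the partial derivatives form a regular sequence. So $\fJ$ has no base points and no linear syzygies.
\end{setup}

\begin{lem}\label{matrix}
If the minors of a $2\times3$ matrix with entries in $V$ belong to $\fJ$, then its rows or its columns are linearly dependent over $\mathbb C$.
\end{lem}

\begin{proof}
Let $q_i$ be the signed minor omitting the $i$-th column. If all $q_i$ vanish, the matrix is the product of a column and a row, one of which is constant, and we are done. Otherwise, after column operations, $q_1,\dots,q_s$ are independent for some $s\ge1$ and the other minors vanish. Each row gives a linear syzygy among $q_1,\dots,q_s$. These syzygies are trivial, so the first column is zero.
\end{proof}

\subsection{Reduction to double covers}

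Suppose first that $h=6$, and let $\omega$ span $W$. The annihilator of $T$ in $H^0(\omega_C^2)$ has dimension $5$, so it equals $V\cdot\omega$. Hence $\fJ$ maps into $V\cdot\omega$. A zero of $\omega$ is not a base point of $V$, and its image in $\PP(V^*)$ is a base point of $\fJ$. This is impossible, so $w\in\{2,3\}$.

Let $B_0\subset B$ be the fibre through $b$ of the moduli map of $P$. Its dimension $m$ is at least $7$ if $w=2$, and at least $4$ if $w=3$. Let $\psi\colon C\to P$ be the natural map, and let $E$ be the quotient of its normal sheaf $\operatorname{coker}(T_C\to W^*\otimes\cO_C)$ by the torsion.

\begin{lem}\label{notbir}
The map $\psi$ is not birational onto its image.
\end{lem}

\begin{proof}
Suppose it is. We use the Arbarello--Cornalba lemma \cite[Chap.~XXI, \S9]{ACG}: at a general point of a family of birational maps of curves, no non-zero torsion section of the normal sheaf is tangent to the family. Applied to $B_0$ and to the translations of $P$, it gives an injection
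\[
T_bB_0\oplus W^*\hookrightarrow H^0(E).
\]
If $w=2$, then $E\subset\omega_C$ and we get $9\le7$. So $w=3$, $h=8$ and $h^0(E)\ge7$.

The curve $C$ is not hyperelliptic. Otherwise all products of two forms would span a space of dimension $15$. But $\dim V\cdot W\ge7$ by Hopf's lemma, and by \eqref{inJ} the image of $\Sym^2V$ has dimension at least $10$ modulo $V\cdot W$.

We have $E=\gamma^*(T_{\PP^2}(-1))$, where $\gamma\colon C\to\PP(W^*)$ is the Gauss map of $\psi$, and $\det E\subset\omega_C$. Thus the wedge product of two sections of $E$ is a holomorphic form, and $\bigwedge^2W^*$ is identified with $W$ in this way. Let $(a_i)$ and $(w_i)$ be dual bases of $W^*$ and $W$. For $t\in H^0(E)$ we have $\sum(a_i\wedge t)w_i=0$ in $H^0(\omega_C^2)$.

Let $\rho(t)\in W\otimes W$ be the projection of $\sum(a_i\wedge t)\otimes w_i$ along $V\otimes W$. The symmetric part of $\rho(t)$ maps into $V\cdot W$. It therefore lies in the annihilator of $T$ in $\Sym^2W$, which has dimension $6-(10-m)=m-4$. So $\rho$ has rank at most $m-1$, while $h^0(E)\ge m+3$. Choosing a four-dimensional subspace $T'\subset\ker\rho$, we obtain
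\[
W^*\wedge T'\subset V,\qquad T'\cap W^*=0 .
\]

For $0\ne a\in W^*$ put $K_a=\{t\in T'\mid a\wedge t=0\}$. We use the Pl\"ucker identity
\begin{equation}\label{plucker}
(a'\wedge t)(a''\wedge t')-(a'\wedge t')(a''\wedge t)=(a'\wedge a'')(t\wedge t')
\end{equation}
to prove two claims.

\begin{itemize}
\item \emph{We have $\dim K_a\le2$.} Otherwise take independent $t_1,t_2,t_3\in K_a$ and a basis $a,a',a''$ of $W^*$. The matrix with rows $(a'\wedge t_j)_j$ and $(a''\wedge t_j)_j$ has independent rows and columns, since the $t_j$ are independent rational multiples of $a$. Its minors vanish on $C$ by \eqref{plucker}. This contradicts \eqref{inJ} and Lemma~\ref{matrix}.

\item \emph{Equality holds for infinitely many $[a]$.} The condition $t\wedge t'\in V$ amounts to three linear equations on the four-dimensional Grassmannian of pencils $\langle t,t'\rangle\subset T'$. So it holds for infinitely many pencils. For each of them, the matrix with rows $(a_i\wedge t)_i$ and $(a_i\wedge t')_i$ has its minors in $\fJ$, by \eqref{plucker} and \eqref{inJ}. Its rows are independent because $W^*$ generates $E$. So its columns are dependent, which means that the pencil is some $K_a$.
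\end{itemize}

If $\dim K_a=2$, then $a$ and $K_a$ give three independent sections of $\cO_C(\gamma^{-1}[a])$. By Clifford's theorem, $\gamma$ has degree at least $5$ onto its image. As $\deg E\le14$, the image is a conic. Then $E=L\oplus L$ with $L$ base point free, $\deg L\le7$ and $h^0(L)\ge4$. Clifford's theorem forces $L$ to be a $g^3_7$, which is birational because $7$ is prime. Castelnuovo's bound gives $g(C)\le6$, a contradiction.
\end{proof}

Thus $\psi$ factors through a cover $C\to D$ of degree $d\ge2$. As $g(D)\le4$ and $J(Y)$ is simple, $J(D)$ is isogenous to $P$. Hence $D$ has genus $w$ and is constant along $B_0$. The cover must then have at least $m$ branch points, so $2h-2-d(2w-2)\ge m$. This gives $d=2$.

The space $V$ consists of the anti-invariant forms, and it embeds $D$ in $\PP^4$ with degree $w+4$. By Riemann--Roch, $D$ lies on at least $6-w$ independent quadrics, and these belong to $\fJ$ by \eqref{inJ}. Four independent elements of $\fJ$ cannot vanish on a curve, so $w=3$. We have shown the following.

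\begin{lem}\label{double}
In Set-up~\ref{cubicsetup} we have $h=8$, and $C$ is a double cover of a curve $D\subset\PP(V^*)$ of genus $3$. The curve $D$ lies on a net of quadrics contained in $\fJ$.
\end{lem}

\subsection{The chordal cubic}

Let $\Gamma\subset\PP^4$ be a rational normal quartic, let $F_0$ be the equation of its secant variety, and let $\fJ_0$ be the span of the partial derivatives of $F_0$. This is an $\mathrm{SL}_2$-invariant hyperplane in the space of quadrics through $\Gamma$.

\begin{lem}\label{chordal}
Let $N\subset\fJ_0$ be a net whose base locus contains an irreducible non-degenerate curve $\Gamma'$. Then $\deg\Gamma'=4$. If the base locus also contains three chords $\overline{p_iq_i}$ of $\Gamma'$ with six distinct end points, then the pairs $\{p_i,q_i\}$ are mutually harmonic.
\end{lem}

\begin{proof}
A linear syzygy of $\fJ_0$ is an infinitesimal automorphism of $F_0$. It preserves the singular locus $\Gamma$, so it is an element of $\mathfrak{sl}_2$ acting on $\Sym^4\mathbb C^2$. Every non-zero such element has rank $4$. Hence $N$ has no linear syzygy, and it is not the net of quadrics of a cubic scroll.

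Two quadrics of $N$ meet in a quartic surface $\Sigma$. It has a single non-degenerate component $\Sigma_1$, of degree $3$ or $4$, which contains $\Gamma$ and $\Gamma'$. By the previous paragraph a third quadric of $N$ cuts $\Sigma_1$ in a curve, of degree $2\deg\Sigma_1\le8$. So either $\Gamma'=\Gamma$, or $\deg\Gamma'=4$, $\Sigma_1=\Sigma$ and the base locus is $\Gamma\cup\Gamma'$. This proves the first assertion, and shows that $\Gamma'=\Gamma$ in the second.

Let $f_{pq}$ be the binary quadric with roots $p,q\in\Gamma$. The polar form of a quadric through $\Gamma$, evaluated at $(p,q)$, equals $(p-q)^2\beta(f_{pq})$ for a quadratic form $\beta$ on $\Sym^2\mathbb C^2$. This identifies the two six-dimensional spaces. The hyperplane $\fJ_0$ becomes the annihilator of the invariant tensor $\kappa\in\Sym^2(\Sym^2\mathbb C^2)$, and $N$ becomes the annihilator of the three tensors $f_{p_iq_i}^2$. Thus $\kappa$ is a linear combination of these three. As $\kappa$ is non-degenerate, the $f_{p_iq_i}$ form an orthogonal basis, which is the harmonicity condition.
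\end{proof}

\begin{proof}[Proof of Theorem~\ref{cubic}]
By Example~\ref{nine} it remains to exclude the situation of Lemma~\ref{double}. Let $H$ be a very general hyperelliptic curve of genus $5$. By \cite{Co2}, $J(H)$ is a limit of intermediate Jacobians $J(Y_t)$ of cubics, which we may take in the image of $B$. The triple points of the theta divisors tend to the point $2g^1_2$. By the Riemann--Kempf theorem this is again a triple point, with tangent cone $F_0$. Hence the spaces $\fJ_t$ tend to $\fJ_0$, and the nets of Lemma~\ref{double} tend to a net $N\subset\fJ_0$.

After a base change, the curves $C_t$ with their involutions have a stable limit $(C_0,\sigma)$, and $\sigma$ has finitely many fixed points. The anti-invariant part of $J(C_0)$ is isogenous to the simple abelian variety $J(H)$. So $\sigma$ acts trivially on the homology of the dual graph, and exactly one orbit of components has anti-invariant holomorphic forms. Since $5+5>8$, this orbit is a single component. Let $Z$ be its normalization. The curve $\Gamma'=Z/\sigma$ is embedded in the base locus of $N$ with degree $g(\Gamma')+4$. By Lemma~\ref{chordal} it is rational, so $Z$ is hyperelliptic of genus $5$.

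The dual graph and its quotient by $\sigma$ have the same Euler characteristic, and hence so does the fixed locus. The fixed locus is non-empty, so it is connected and the graph is obtained from it by attaching trees. These trees consist of rational curves, and by stability there are none. Thus $\sigma$ fixes every component, node and branch. A component other than $Z$ would be rational with at most two nodes, which is again excluded by stability. So $C_0$ is obtained from $Z$ by gluing three pairs $\{p_i,q_i\}$ of Weierstrass points.

Near such a node the family has equation $xy=t^k$, and $\sigma(x,y)=(-x,-y)$. A basis of anti-invariant forms can be written as $(\mathbf p\,x+\mathbf q\,y+\cdots)\,dx/x$, where the vectors $\mathbf p,\mathbf q$ represent $p_i,q_i\in\Gamma'$. The image of the point $(\lambda t^{k/2},\lambda^{-1}t^{k/2})$ tends to $[\lambda\mathbf p+\lambda^{-1}\mathbf q]$. Therefore the three chords lie in the base locus of $N$, and the three pairs are harmonic by Lemma~\ref{chordal}.

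So $Z$ belongs to a family of dimension less than $9$. This is impossible, because $J(Z)$ is isogenous to $J(H)$ and $H$ is very general in a family of dimension $9$.
\end{proof}

\section{Quartic double solids and Prym varieties}

We prove Theorem~\ref{main} in four steps. The first two concern arbitrary degenerations of Prym varieties, and the last two concern quartic double solids.

We first recall what we need about nodal curves. A \emph{Beauville pair} $(Z,\sigma)$ is a connected nodal curve with an involution whose fixed points are exactly the nodes and which does not exchange the branches at any node. Its Prym variety $P(Z)$ is principally polarized of dimension $p=p_a(Z/\sigma)-1$. It is the limit of the Prym varieties of the smoothings of the pair, so it lies in $\cP_p$ \cite{Be1}. Two complementary subcurves of $Z/\sigma$ meet in an even number of points. The pair satisfies \emph{condition} (S) if this number is always at least $4$.

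\begin{enumerate}
\item[(P1)] If $Z=Z_1\cup Z_2$ and $Z_1\cap Z_2$ consists of two points, then $P(Z)\simeq P(Z_1')\times P(Z_2')$, where $Z_i'$ is $Z_i$ with these points identified \cite[Lemma 4.11]{Be1}.
\item[(P2)] Under (S), $P(Z)$ is indecomposable unless $Z/\sigma$ is hyperelliptic \cite[Theorem 4.10]{Be1}.
\item[(P3)] Under (S), $P(Z)$ is a product of Jacobians if and only if $Z/\sigma$ is hyperelliptic, trigonal, quasi-trigonal, or a plane quintic with an even cover \cite[Main Theorem]{Sh}.
\end{enumerate}
Here hyperelliptic and trigonal mean that there is a finite map to $\PP^1$ of degree $2$ and $3$ respectively. A quasi-trigonal curve is a hyperelliptic curve with two smooth points identified.

A one-parameter family of principally polarized abelian varieties has, after a finite base change, a semi-abelian limit $G$. The abelian part $B$ of $G$ is principally polarized and is the limit in the Satake compactification. If the torus of $G$ has rank one, then $G$ is determined by a class $e\in B^\vee=B$, defined up to sign. In that case $(B,\pm e)$ is the limit in Mumford's partial compactification \cite{Mu}.

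\subsection{The abelian part of a limit of Prym varieties}

The following description is essentially known (cf.\ \cite{Be1,ABH}). We include the argument because we need to keep track of the polarization.

\begin{setup}\label{prymsetup}
Let $(Z_t,\sigma)$, for $t\ne0$, be a family of smooth connected curves with a free involution, and let $Z_0$ be the stable limit. The involution extends to $Z_0$. Its fixed points are nodes whose branches are not exchanged, since any other fixed point would deform to $Z_t$. The limit $G$ of the Prym varieties is the identity component of the anti-invariant part of $J(Z_0)$. Let $B$ be the abelian part of $G$, and let $Z^\nu$ be the normalization of $Z_0$.

Normalize $Z_0$ at the nodes that are not fixed, and call \emph{pieces} the $\sigma$-orbits of connected components of the result. A piece $Z$ is either a Beauville pair or a disjoint union $D\sqcup\sigma D$ with $D$ smooth. In the second case we put $P(Z)=J(D)$.
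\end{setup}

\begin{lem}\label{pieces}
The variety $B$ is the polarized product of the $P(Z)$, over all pieces $Z$. The dual of the natural map $B\to J(Z^\nu)$ is the map $u\colon J(Z^\nu)\to B$ induced by $1-\sigma$.
\end{lem}

\begin{proof}
The lattice of $P(Z_t)$ is $\Lambda=(1-\sigma)H_1(Z_t,\ZZ)$, with the unimodular form $\frac12\langle\ ,\ \rangle$. Let $M$ be the span of the vanishing cycles, so that $M^\perp/M=H_1(Z^\nu,\ZZ)$. Then $H_1(B,\ZZ)$ is the image of $\Lambda\cap M^\perp$ in $H_1(Z^\nu,\ZZ)$, with the same form. It has finite index in the anti-invariant part.

Let $\Sigma\subset Z_t$ be the subsurface with boundary that collapses to a piece $Z$. Capping its boundary with discs gives a smoothing $\widehat\Sigma$ of $Z$, and $H_1(P(Z),\ZZ)=(1-\sigma)H_1(\widehat\Sigma,\ZZ)$. Every class on $\widehat\Sigma$ comes from a class $\alpha$ on $\Sigma$. The class $(1-\sigma)\alpha\in\Lambda$ is disjoint from the vanishing cycles of the non-fixed nodes. It is orthogonal to those of the fixed nodes, because they are $\sigma$-invariant. Hence $H_1(P(Z),\ZZ)\subset H_1(B,\ZZ)$.

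The orthogonal sum of these sublattices is unimodular and has finite index, so it is all of $H_1(B,\ZZ)$. The last assertion follows from the identity $\frac12\langle(1-\sigma)\alpha,\beta\rangle=\langle\alpha,\beta\rangle$ for anti-invariant $\beta$.
\end{proof}

\begin{cor}\label{closed}
The locus of abelian varieties of Prym type is closed in $\cA_n$. Being of Prym type is inherited by polarized direct factors and by abelian parts of limits.
\end{cor}

\begin{proof}
The locus is a finite union of images of products of the $\cP_p$ under finite maps, so it is closed. By Lemma~\ref{pieces}, every point in the Satake closure of $\cP_p$ is a product of Jacobians and of Prym varieties of Beauville pairs. Since the product maps extend to the Satake compactifications, this gives the statement on limits. By (P1), (P2) and (P3), each indecomposable factor of such a product is again a Jacobian or the Prym variety of a Beauville pair. The decomposition into indecomposable factors is unique, which gives the statement on direct factors.
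\end{proof}

\subsection{The extension class}

We start with Beauville pairs whose Prym variety is a Jacobian.

\begin{lem}\label{abelprym}
Let $(Z,\sigma)$ be a Beauville pair satisfying \textup{(S)}, with $P(Z)\simeq J(C)$ for a smooth curve $C$ of genus $g\ge6$. Then $(1-\sigma)(p-q)\in W_2-W_2$ for any two smooth points $p,q$ on the same component of $Z$.
\end{lem}

\begin{proof}
The curve $Z/\sigma$ is stable of genus at least $7$. By (P3) it is hyperelliptic, trigonal or quasi-trigonal. In each case it is the stable model of a nodal curve with a finite map of degree $3$ to $\PP^1$. Indeed, in the hyperelliptic case we attach, at one point, a copy of $\PP^1$ mapping identically. In the quasi-trigonal case we join the two identified points by such a copy, unless they have the same image in $\PP^1$, in which case the curve is hyperelliptic.

Such a triple cover can be smoothed. Near a node it has the form $(x,y)\mapsto x^a+y^b$ on $xy=0$, and we may replace $xy=0$ by $xy=t$ without changing the cover outside a small disc. So $Z/\sigma$ is a limit of smooth, simply branched triple covers of $\PP^1$. The map from the deformation space of $(Z,\sigma)$ to that of $Z/\sigma$ squares the node parameters, so it is finite and surjective. Hence $(Z,\sigma)$ is a limit of smooth pairs $(Z_t,\sigma)$ over such trigonal curves.

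We now apply Recillas' theorem \cite{Re}, \cite[\S12.7]{BL}. It gives smooth tetragonal curves $C_t$ of genus $g$ with $P(Z_t)\simeq J(C_t)$. Moreover, $Z_t$ is the curve of divisors $x+y$ contained in a member of the $g^1_4$, and $Z_t\subset C_t^{(2)}\to J(C_t)$ is the Abel--Prym map. So the assertion holds for $Z_t$.

Since $J(C_t)$ tends to $J(C)$, the stable limit of $C_t$ is $C$ by the Torelli theorem. The sets $W_2-W_2$ form a closed family, and they are preserved by polarized isomorphisms. We conclude by extending $p$ and $q$ to sections and passing to the limit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rankone}]
The point $(J(C),\pm e)$ of the partial compactification lies in the closure of the locus of Prym varieties of smooth curves. So we may assume that we are in Set-up~\ref{prymsetup}, with $B=J(C)$.

Let $\mathcal G$ be the dual graph of $Z_0$. The extension $J(Z_0)$ of $J(Z^\nu)$ is classified by the map $c\colon H_1(\mathcal G,\ZZ)\to J(Z^\nu)$ that sends a cycle to the sum, over its edges, of the differences of the two preimages of the node. The inclusion $G\subset J(Z_0)$ induces a non-zero map $r\colon H_1(\mathcal G,\ZZ)\to\ZZ$ of character groups. By functoriality of extension classes and Lemma~\ref{pieces},
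\[
u(c(\gamma))=r(\gamma)\,e\qquad\text{for all }\gamma\in H_1(\mathcal G,\ZZ).
\]
Choose a simple cycle $\gamma$ with $r(\gamma)\ne0$. It passes through each vertex at most once. So on each component of $Z^\nu$ the divisor $c(\gamma)$ is zero or a difference of two points.

As $B$ is simple, exactly one $\sigma$-orbit of components of $Z^\nu$ has anti-invariant holomorphic forms, and $u$ vanishes on the Jacobians of the other components. There are two cases.

\begin{itemize}
\item \emph{Case 1: the orbit is $D\sqcup\sigma D$.} By Lemma~\ref{pieces}, $u$ restricts to a polarized isomorphism $J(D)\simeq J(C)$. Since $u\circ\sigma=-u$, we have $r(\gamma)e=u(p-q+p'-q')$ for four points of $D$. This lies in $W_2-W_2$ by the Torelli theorem.

\item \emph{Case 2: the orbit is a single component $D$.} Then $r(\gamma)e=u(p-q)$ with $p,q\in D$, and $B$ is the Prym variety of the piece containing $D$. Applying (P1) repeatedly, we obtain a Beauville pair $Z$ satisfying (S), with $P(Z)\simeq J(C)$, such that $D$ normalizes one of its components.

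Let $u'\colon J(D)\to P(Z)\simeq J(C)$ be induced by $1-\sigma$. Both $u'$ and $u|_{J(D)}$ are anti-invariant and restrict to isogenies on the anti-invariant part of $J(D)$. As $\End J(C)=\ZZ$, they differ by a rational scalar. They pull the polarization back to the same class, so the scalar is $\pm1$. By Lemma~\ref{abelprym}, $u'(p-q)\in W_2-W_2$ for general $p,q\in D$, and hence for all $p,q$.\qedhere
\end{itemize}
\end{proof}

\subsection{The double quadric}

Let $Q$ be a non-degenerate quadratic form on $\PP^3$. Choose a quartic form $R$ such that $C=\{Q=R=0\}$ is a very general curve of bidegree $(4,4)$ on $S=\{Q=0\}\simeq\PP^1\times\PP^1$. Then $C$ has genus $9$, and $\End J(C)=\ZZ$ by \cite{CvG}. Put $\delta=\cO_C(1,-1)\in J(C)$, and consider the double solids
\[
X_s=\{w^2=Q^2+sR\}\subset\PP(1,1,1,1,2).
\]

\begin{lem}\label{limit}
As $s\to0$, the varieties $J(X_s)$ tend to the extension of $J(C)$ by $\mathbb G_m$ with class $k\delta$, for some integer $k\ne0$.
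\end{lem}

\begin{proof}
The total space is $(w-Q)(w+Q)=sR$. Near $s=0$ it is singular only along $C$, where it has ordinary double points in the transverse direction. Blowing up one component of the central fibre gives a projective semistable degeneration. Its central fibre is $X_0=X'\cup_SX''$, with $X'=\PP^3$ and $X''=\mathrm{Bl}_C\PP^3$.

Let $\ell_1,\ell_2$ be lines in the two rulings of $S$. The kernel of $H_2(S)\to H_2(X')\oplus H_2(X'')$ is generated by $\ell_1-\ell_2$, and the Mayer--Vietoris sequence gives
\[
0\to H_3(X'',\ZZ)\to H_3(X_0,\ZZ)\to\ZZ\,(\ell_1-\ell_2)\to0 .
\]
The class of this extension of mixed Hodge structures is the Abel--Jacobi image of $\ell_1-\ell_2$ in $J(X'')=J(C)$ (cf.\ \cite{Ca}). By the blow-up formula it is $\pm(\ell_1\cap C-\ell_2\cap C)=\pm\delta$. Dually, $H^3(X_0,\ZZ)(2)$ is the first homology of the extension $G'$ of $J(C)$ by $\mathbb G_m$ with class $\pm\delta$.

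By the Clemens--Schmid sequence \cite{Mo}, $H^3(X_0,\mathbb Q)$ surjects onto the monodromy invariants of $H^3(X_s,\mathbb Q)$. The first space has dimension $19$ and the second has dimension $20$, so the limit $G$ of $J(X_s)$ has positive toric rank. The surjection gives a surjective homomorphism $G'\to G$, which is therefore an isogeny. It respects the principal polarizations of the abelian parts, since both come from the cup product. Hence it is an isomorphism on abelian parts, and $G$ is the push-out of $G'$ by a non-zero power map of $\mathbb G_m$.
\end{proof}

\subsection{Curves of bidegree $(4,4)$}

It remains to show that $\delta$ violates the conclusion of Theorem~\ref{rankone}.

\begin{lem}\label{noneff}
We have $H^0(\cO_C(a,1-a))=0$ for every integer $a\ne0,1$.
\end{lem}

\begin{proof}
By symmetry we may assume $a\ge2$. By semicontinuity it suffices to treat the divisor $4\Delta$ in place of $C$, where $\Delta\subset\PP^1\times\PP^1$ is the diagonal. Let $\mathrm{SL}_2$ act diagonally, and write $S^n=\Sym^n\mathbb C^2$.

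The sheaf $L=\cO_{4\Delta}(a,1-a)$ has a filtration whose quotients are line bundles on $\Delta$ of degrees $1,-1,-3,-5$. So $H^0(L)$ embeds equivariantly in $S^1$. As $H^0(S,\cO(a,1-a))=0$, it also embeds in $H^1(S,\cO(a-4,-a-3))$. This space is zero if $a<4$, and is $S^{a-4}\otimes S^{a+1}$ otherwise. By the Clebsch--Gordan formula it contains only representations $S^n$ with $n\ge5$. Hence $H^0(L)=0$.
\end{proof}

\begin{lem}\label{delta}
No multiple $n\delta$ with $n\ne0$ lies in $W_2-W_2$. In particular $n\delta\ne0$.
\end{lem}

\begin{proof}
We may replace $C$ by the geometric generic member of $|\cO_S(4,4)|$. Let $K$ be the function field of this linear system. The universal curve is a projective bundle over $S$, so every divisor on $C$ defined over $K$ has class $\cO_C(a,b)$ for some $a,b$. Its degree is therefore divisible by $4$.

The only pencils of degree at most $4$ on $C$ are the two rulings. Indeed, a general divisor in the moving part of such a pencil fails to impose independent conditions on the canonical system, which is cut out by quadrics. So it consists of four collinear points.

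Let $A$ be one of the rulings. By Lemma~\ref{noneff}, the classes $A+n\delta$ and $A-n\delta$ are not both effective. In particular $n\delta\ne0$.

Suppose now that $n\delta\sim D_1-D_1'$, with $D_1,D_1'$ effective, disjoint and of degree $1$ or $2$. If $D_2-D_2'$ were a different such expression, then $D_1+D_2'$ and $D_2+D_1'$ would be distinct and linearly equivalent. They would belong to a ruling $A$, and both
\[
A+n\delta\sim D_1+D_2\qquad\text{and}\qquad A-n\delta\sim D_1'+D_2'
\]
would be effective. So the expression is unique. Then $D_1$ is invariant under $\mathrm{Gal}(\overline K/K)$, which is impossible because its degree is $1$ or $2$.
\end{proof}

To pass to Gushel--Mukai threefolds we use the following theorem of Kuznetsov and Shinder \cite[Corollary 1.7 and Appendix]{KS}.

\begin{enumerate}
\item[(KS)] The intermediate Jacobian of a smooth quartic double solid is a limit in $\cA_{10}$ of intermediate Jacobians of smooth prime Fano threefolds of genus $6$. The intermediate Jacobian of the blow-up of a one-nodal double Veronese cone at its node is a limit in $\cA_{20}$ of those of smooth prime Fano threefolds of genus $4$.
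\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{main}]
Both families of threefolds are irreducible, and being of Prym type is a closed condition. So it suffices to find one member of each family whose intermediate Jacobian is not of Prym type. By (KS) it is enough to find a quartic double solid.

For general $s$ the variety $J(X_s)$ is indecomposable. Otherwise, after a base change, the limit of Lemma~\ref{limit} would be a non-trivial product. As $J(C)$ is simple, one factor would be $\mathbb G_m$, so that $k\delta=0$. This is excluded by Lemma~\ref{delta}.

If the $J(X_s)$ were of Prym type, they would therefore lie in $\cP_{10}$. Theorem~\ref{rankone} and Lemma~\ref{limit} would give $rk\delta\in W_2-W_2$ with $rk\ne0$, contradicting Lemma~\ref{delta}.
\end{proof}

\section{Conic bundle structures on Fano threefolds}

Let $X$ be a smooth projective rationally connected threefold. Birational modifications change $J(X)$ only by adding or removing Jacobian factors \cite{CG}. By Corollary~\ref{closed}, whether $J(X)$ is of Prym type is thus a birational invariant.

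If $X$ is birational to a conic bundle, then by Sarkisov's theorem it is birational to a standard conic bundle over a rational surface. The intermediate Jacobian of the latter is the product of the Prym varieties of the Beauville pairs lying over the connected components of the discriminant $\Delta$ (see \cite{Be2,Sh,Pr1}). This is usually stated for connected $\Delta$. In general the components give mutually orthogonal principally polarized factors, and these fill the intermediate Jacobian because $b_3=2p_a(\Delta)-2$. Hence
\begin{equation}\label{cb}
X\text{ birational to a conic bundle}\ \Longrightarrow\ J(X)\text{ of Prym type}.
\end{equation}

Fix a general quartic double solid $Y=\{w^2=F\}$. Let $S\subset Y$ be the preimage of a plane, and assume that $S$ is smooth or has a single node. Put $U=Y\setminus S$.

\begin{prop}\label{special}
Let $\mathcal X\to T$ be a flat projective family over an irreducible variety, whose general fibre is a rationally connected threefold. Suppose that some fibre contains an open subscheme isomorphic to $U$. Then the intermediate Jacobian of a desingularization of the general fibre is not of Prym type.
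\end{prop}

\begin{proof}
The fibres can be resolved simultaneously over a dense open subset of $T$. If the assertion fails, then by Corollary~\ref{closed} all these resolutions have intermediate Jacobians of Prym type. Pull the family back to a smooth curve that passes through the given fibre and meets this open set. The morphism is smooth along $U$, so we can resolve the total space without changing $U$. We get a family $X_t$ with $U\subset X_0$, whose nearby fibres are smooth with $J(X_t)$ of Prym type. The abelian part $B$ of their limit is then of Prym type.

We have $H^3(S,\ZZ)=0$. In the nodal case this holds because the exceptional $(-2)$-curve is primitive in the cohomology of the resolution. So $H^3_c(U,\ZZ)\to H^3(Y,\ZZ)$ is surjective, and its kernel has weights at most $2$. The composition
\[
H^3_c(U,\ZZ)\to H^3(X_0,\ZZ)\to H^3_{\lim}(X_t,\ZZ)
\]
is a morphism of mixed Hodge structures and preserves the cup product. In weight $3$ it gives an isometric embedding of $H^3(Y,\ZZ)$ in the lattice of $B$. As $H^3(Y,\ZZ)$ is unimodular, $J(Y)$ is a polarized direct factor of $B$. This contradicts Theorem~\ref{main} and Corollary~\ref{closed}.
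\end{proof}

\begin{proof}[Proof of Theorem~\ref{list}]
We give three degenerate hypersurfaces. In each of them the open set $\{x_0\ne0\}$ is isomorphic to $U$, where $S$ lies over the plane $x_0=0$.

\begin{itemize}
\item Take the plane to be general. The hypersurface $v^2=x_0^2F$ in $\PP(1,1,1,1,3)$ is a degenerate sextic double solid.

\item Take the plane to be general, and let $x_0=x_1=0$ be a bitangent line of $\{F=0\}$. Then $F\equiv q^2$ modulo $(x_0,x_1)$ for a quadric $q$. The quartic $(x_0y+q)^2=F$ in $\PP^4$ contains the plane $x_0=x_1=0$.

\item Take the tangent plane at a general point $(0:0:0:1)$ of $\{F=0\}$. Then $F=x_0x_3^3+f_2x_3^2+f_3x_3+f_4$, with $f_i$ a form of degree $i$ in $x_0,x_1,x_2$. Setting $z=x_0x_3$ and $v=x_0w$ gives the sextic
\[
v^2=z^3+f_2z^2+x_0f_3z+x_0^2f_4\qquad\text{in }\PP(1,1,1,2,3).
\]
It is singular at $(0:0:1:0:0)$. The general sextic singular at this point is a general one-nodal double Veronese cone.
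\end{itemize}

By Proposition~\ref{special}, the intermediate Jacobian is not of Prym type for a general sextic double solid, a general quartic, a general quartic containing a plane, and a general smooth or one-nodal double Veronese cone. By (KS) and Corollary~\ref{closed}, the same holds for a general prime Fano threefold of genus $4$. Theorem~\ref{main} covers genus $6$ and quartic double solids, and the two families of blow-ups follow by birational invariance. By \eqref{cb}, none of these threefolds is birational to a conic bundle.

By the classification of Fano threefolds, the members of the other $97$ families are rational or birational to conic bundles (see \cite[Chap.~12]{IP} and \cite[\S14]{Pr1}). Rational threefolds are also birational to conic bundles, so by \eqref{cb} both properties hold for these families.
\end{proof}

\end{document}
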